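\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title[Common roots of associated Legendre functions]{Common roots of associated Legendre functions\\ and a question of Bourgain and Rudnick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deng recently proved Stieltjes' conjecture that Legendre polynomials $P_N$ of distinct degrees have no common nonzero root. We prove the same statement for the derivatives $P_N^{(k)}$ of every order $k$, with at most finitely many exceptions in total. We show that $P_N^{(k)}$ is irreducible, apart from a possible factor $x$, once $N$ is large and $N-k$ exceeds a fixed power of $\log N$. The best previous range was about $k\le N/17$. In the new range, $P_N^{(k)}$ shares no nonzero root with any other $P_{N'}^{(k')}$. Finally, each nonzero number is a root of only finitely many $P_N^{(k)}$ with $0\le k\le N$. This answers a question of Bourgain and Rudnick on nodal circles of spherical harmonics, and proves a conjecture of Mangoubi and Weller Weiser on harmonic functions vanishing on a cone.
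\end{abstract}

\maketitle

\section{Introduction}

Let $P_N$ be the Legendre polynomial of degree $N$ and $P_N^{(k)}$ its $k$th derivative. Throughout,
\[
0\le k\le N,\qquad n=N-k,\qquad \epsilon\in\{0,1\},\qquad \epsilon\equiv n \pmod 2 .
\]
The polynomial $P_N^{(k)}$ is a constant multiple of the Gegenbauer polynomial $C_n^{k+1/2}$ and of the Jacobi polynomial $P_n^{(k,k)}$. Its $n$ roots are simple and lie in $(-1,1)$. They are the zeros in that interval of the associated Legendre function of degree $N$ and order $k$. They also give the nodal parallels of the zonal harmonic of degree $n$ on the sphere $S^{2k+2}$.

\subsection{Previous results}
In 1890 Stieltjes conjectured that Legendre polynomials of distinct degrees have no common nonzero root. Deng proved this in \cite{D1}. In \cite{D2} he proved the stronger conjecture that $P_N(x)/x^\epsilon$ is irreducible over $\Q$ for $N\ge2$. Independently, Kadets and Mangoubi \cite{KM} showed that a nonzero root of $P_N$ is a root of at most $2N$ Legendre polynomials.

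For $k>0$, the strongest results we know are due to Nguyen-Dang \cite{ND}. He proved that $P_N^{(k)}(x)/x^\epsilon$ is irreducible when $k\le1$ and $n\ge2$, and deduced that distinct members of $\{P_N,P_N':N\ge1\}$ have no common nonzero root. He also proved irreducibility when $\fl{n/2}\ge\max\{100k,1000\}$, and when $\fl{n/2}\ge\max\{8k,M_0\}$ for an absolute constant $M_0$. The last range is roughly $k\le N/17$.

The geometric problem behind Stieltjes' conjecture involves all orders $k$ at once. Bourgain and Rudnick \cite[\S1.4]{BR} asked whether a parallel of $S^2$ other than the equator can lie on the nodal sets of eigenfunctions with infinitely many eigenvalues. Equivalently, can a number $x_0\ne0$ be a root of infinitely many $P_N^{(k)}$?

Mangoubi and Weller Weiser \cite[Conjectures 1 and $1'$]{MW} conjectured that this does not happen for $x_0=1/\sqrt3$. Equivalently, the harmonic functions on the unit ball that vanish on the cone $x^2+y^2=2z^2$ should form a finite-dimensional space. They showed that $P_N^{(k)}(1/\sqrt3)=0$ forces $k$ to be even, with at most one $N$ for each $k$. Nguyen-Dang \cite{ND} added the restriction $23k>4(N-1)$ for large $N$. To our knowledge, both the question and the conjecture have remained open.

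\subsection{New results}
There are effectively computable absolute constants $C,c>0$ for which the following three theorems hold.

\begin{theorem}[Common roots]\label{thm:common}
Let $0\le k\le N$ and $0\le k'\le N'$, with $(N,k)\ne(N',k')$. Then $P_N^{(k)}$ and $P_{N'}^{(k')}$ have no common nonzero root in each of the following cases:
\begin{enumerate}
\item[(a)] $k=k'$ and $\max\{N,N'\}\ge C$;
\item[(b)] $N-k\ge\max\{C,(\log N)^C\}$, with no condition on $(N',k')$.
\end{enumerate}
\end{theorem}

The constant in (a) does not depend on $k$. So the analogue of Deng's theorem holds without exception for every order $k\ge C$, that is, for zonal harmonics on every sphere of sufficiently large even dimension. Over all orders together it has at most finitely many exceptions $(k,N,N')$.

\begin{theorem}[Irreducibility]\label{thm:irred}
If $N-k\ge\max\{C,(\log N)^C\}$, then $P_N^{(k)}(x)/x^\epsilon$ is irreducible over $\Q$.
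\end{theorem}

\begin{theorem}[Degrees of roots]\label{thm:degree}
For all $0\le k\le N$, every nonzero root $x_0$ of $P_N^{(k)}$ satisfies
\[
[\Q(x_0):\Q]\ \ge\ c\,\frac{N-k}{\log N}\ \ge\ \frac{c\,x_0^2}{4}\cdot\frac{N}{\log N}.
\]
In particular, each nonzero number is a root of $P_N^{(k)}$ for only finitely many pairs $(N,k)$.
\end{theorem}

\begin{corollary}\label{cor:geometry}
Let $q\ge0$ be an integer, and let $\Gamma=\{\theta=\theta_0\}$ be the parallel of colatitude $\theta_0$ on $S^{2q+2}$, where $0<\theta_0<\pi$ and $\theta_0\ne\pi/2$.
\begin{enumerate}
\item[(a)] Only finitely many Laplace eigenvalues have a nonzero eigenfunction vanishing on $\Gamma$.
\item[(b)] The harmonic functions on the unit ball of $\mathbb R^{2q+3}$ that vanish on the cone over $\Gamma$ form a finite-dimensional space.
\end{enumerate}
\end{corollary}

For $q=0$, part (a) answers the question of Bourgain and Rudnick. Part (b) with $q=0$ and $\cos\theta_0=1/\sqrt3$ proves the conjecture of Mangoubi and Weller Weiser. The corollary is false on $S^3$, where the zonal harmonics are $\sin((m+1)\theta)/\sin\theta$.

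Some lower bound on $N-k$ is needed in Theorems \ref{thm:common}(b) and \ref{thm:irred}. Indeed, $P_{k+2}^{(k)}$ is a multiple of $(2k+3)x^2-1$. This polynomial is reducible when $2k+3$ is a square, and it always divides $P_{3k+5}^{(3k+2)}$. We have not computed $C$, and we do not prove that the finite exceptional set in Theorem \ref{thm:common}(a) is empty.

\subsection{Method and sources}
We compare the real and $p$-adic sizes of the derivative of $P_N^{(k)}$ at its roots. This comparison, with its use of projective distances and of a monotone quantity attached to the differential equation, comes from \cite{D2} and \cite{ND}. We prove the forms that we need, and use no theorem from those papers. There are three further steps.

First, we locate the multiple roots of $P_N^{(k)}$ modulo each prime $p>\sqrt{2N}$ in terms of $\fl{(N-k)/p}$ and $\fl{(N+k)/p}$. This rules out factors of small degree for every value of $k/N$. Second, an energy inequality summed over all places, in the spirit of \cite{FR}, rules out factorizations into two large factors. Third, when $N-k$ is very small compared with $N$, we show that a common root is integral at all large primes, and that this contradicts the product formula.

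Besides standard formulas for Jacobi polynomials \cite[Chapter IV]{Sz}, we use the prime number theorem, the estimate $\sum_{p\le n}(\log p)/p\ll\log n$, and the following two facts.
\begin{enumerate}
\item[(E)] If $\mu$ is a difference of two compactly supported probability measures on $\mathbb C$ of finite logarithmic energy, then $\iint\log|z-z'|\,d\mu(z)\,d\mu(z')\le0$. See \cite[Lemma I.1.8]{ST}.
\item[(S)] There are absolute constants $c_1,c_2>0$ such that, for large $n$ and $2\le E\le n^{c_1}$, at least $c_2n/\log E$ integers in $(n/4,n/2]$ have no prime factor $\le E$. This follows from the fundamental lemma of the sieve \cite[Theorem 2.5]{HR} and Mertens' theorem.
\end{enumerate}
All implied constants and thresholds are absolute and effective. The letter $p$ denotes a prime, and $y^+=\max\{y,0\}$.

\section{Real estimates}

There are no nonzero roots when $n\le1$, so assume $n\ge2$. We use the variable $z$ with $x=2z-1$. Put $\Phi=(1+zX)(1+(z-1)X)$. For integers $M,m\ge0$, let
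\begin{equation}\label{eq:J}
J_{M,m}(z)=[X^m]\,\Phi^M=\sum_{j=0}^m\binom Mj\binom M{m-j}z^j(z-1)^{m-j}.
\end{equation}
Then $J_{M,m}(1-z)=(-1)^mJ_{M,m}(z)$. By \cite[(4.3.2)]{Sz}, $J_{N,n}(z)=P_n^{(k,k)}(2z-1)$.

Let $G\in\Z[z]$ be $J_{N,n}$ divided by the greatest common divisor of its coefficients. It is a constant multiple of $P_N^{(k)}(2z-1)$. Let $\cZ\subset(0,1)$ be its set of roots. A \emph{factor} is a nonconstant divisor $A$ of $G$ in $\Z[z]$ with positive leading coefficient. We write $A(\infty)$ for that coefficient and $\cZ_A$ for the set of roots of $A$, and we put
\[
a=\deg A,\qquad h=\frac1a\log A(\infty).
\]

The numbers $G(0),G(1)$ divide $\binom Nn$, and $G(\infty)$ divides $\binom{2N}n$. A prime power dividing a nonzero binomial coefficient $\binom Mm$ is at most $M$. Hence
\begin{equation}\label{eq:ends}
p^{v_p(G(\sigma))}\le2N,\qquad |G(\sigma)|\le(2N)^n\qquad(\sigma=0,1,\infty).
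\end{equation}
With $\Lambda=n(n+2k+1)$, the polynomial $G$ solves
\begin{equation}\label{eq:ode}
z(1-z)y''+(k+1)(1-2z)y'+\Lambda y=0.
\end{equation}
For $y=\sum y_jz^j$ over any field, this equation is equivalent to
\begin{equation}\label{eq:rec}
j(j+k)\,y_j=(j-1-n)(j+n+2k)\,y_{j-1}\qquad(j\ge1).
\end{equation}
Exactly one of $G(1/2)$ and $G'(1/2)$ is nonzero. Define the positive integer
\[
g=2^n\bigl(|G(1/2)|+|G'(1/2)|\bigr).
\]

\begin{lemma}\label{lem:real}
\begin{enumerate}
\item[(a)] $1/(2N)\le\max_{\alpha\in\cZ}(2\alpha-1)^2\le4n/N$.
\item[(b)] Distinct roots of $G$ differ by at least $(2N)^{-4}$.
\item[(c)] $|G'(\alpha)|\ge2^{-n}g$ for every $\alpha\in\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the three-term recurrence, the numbers $2\alpha-1$ are the eigenvalues of the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt{b_j}$, where
\[
b_j=\frac{j(j+2k)}{4(j+k)^2-1}\le\frac j{j+k}\le\frac nN\qquad(1\le j<n).
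\]
The norm of this matrix is at most $2\sqrt{n/N}$, and at least $\sqrt{b_1}=(2k+3)^{-1/2}\ge(2N)^{-1/2}$.

(b) By \eqref{eq:rec}, $\sum_{\alpha}1/\alpha=\Lambda/(k+1)\le\Lambda$. By symmetry, all roots lie in $[1/\Lambda,1-1/\Lambda]$, where $z(1-z)\ge1/(2\Lambda)$. Let $\alpha<\beta$ be roots and let $M=\max_{[\alpha,\beta]}|G'|$. On $[\alpha,\beta]$ we have $|G|\le M$, so \eqref{eq:ode} and $k+1\le\Lambda$ give $|G''|\le4\Lambda^2M$. Since $G'$ has a zero in this interval, $M\le4\Lambda^2M(\beta-\alpha)$. Finally, $\Lambda\le2N^2$.

(c) By \eqref{eq:ode}, the function $\Lambda G^2+z(1-z)G'^2$ has derivative $(2k+1)(2z-1)G'^2$. It is therefore smallest at $z=1/2$. Thus
$\frac14G'(\alpha)^2\ge\Lambda G(1/2)^2+\frac14G'(1/2)^2$, which gives the claim.
\end{proof}

\begin{lemma}\label{lem:height}
Let $A$ be a factor with $A(1/2)\ne0$. Then $1\le|A(\sigma)|\le e^{ah}$ for $\sigma=0,1,\infty$, and
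\[
h\ge\tfrac12\log5,\qquad h\ge\tfrac12\log\frac N{4n}.
\]
\end{lemma}

\begin{proof}
The first claim holds because the roots lie in $(0,1)$. The number $2^a|A(1/2)|=e^{ah}\prod_{\cZ_A}|2\alpha-1|$ is a positive integer. With Lemma \ref{lem:real}(a), this gives the last inequality. For the remaining one we use a classical polynomial from the integer Chebyshev problem. The maximum of $z^2(1-z)^2|2z-1|$ on $[0,1]$ is $5^{-5/2}$, so
\[
1\le A(0)^2A(1)^2\,2^a|A(1/2)|\le e^{5ah}5^{-5a/2}.\qedhere
\]
\end{proof}

\section{$p$-adic distances between roots}

For each $p$, fix an embedding $\overline\Q\subset\overline\Q_p$, and write $v=v_p$, with $v(p)=1$. A bar over a polynomial or a point denotes its reduction. For $\xi\in\overline\Q_p\setminus\{0,1\}$ put
\[
\lambda_0(\xi)=v(\xi)^+,\quad\lambda_1(\xi)=v(1-\xi)^+,\quad\lambda_\infty(\xi)=(-v(\xi))^+,\quad
\nu(\xi)=\max\{v(\xi),v(1-\xi)\}.
\]
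Thus $\lambda_\sigma(\xi)>0$ exactly when $\xi$ reduces to $\sigma$ in $\mathbb P^1(\overline\F_p)$. We call $\xi$ \emph{regular} at $p$ if all three $\lambda_\sigma(\xi)$ vanish. Every factor $A$ is primitive, so Gauss's lemma gives
\begin{equation}\label{eq:gauss}
\sum_{\alpha\in\cZ_A}\lambda_\sigma(\alpha)=v(A(\sigma))\qquad(\sigma=0,1,\infty).
\end{equation}

For distinct $\alpha,\beta\in\cZ$, let
\[
\delta_p(\alpha,\beta)=v(\alpha-\beta)+\lambda_\infty(\alpha)+\lambda_\infty(\beta).
\]
This number is nonnegative, and it is positive exactly when $\alpha$ and $\beta$ have the same reduction in $\mathbb P^1(\overline\F_p)$. We split it as $\delta_p=\kappa_p+\rho_p$, where
\begin{equation}\label{eq:split}
\kappa_p(\alpha,\beta)=\sum_{\sigma=0,1,\infty}\min\{\lambda_\sigma(\alpha),\lambda_\sigma(\beta)\},\qquad
\rho_p(\alpha,\beta)=\bigl(v(\alpha-\beta)-\nu(\alpha)\bigr)^+.
\end{equation}
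To check this identity, note that $\delta_p=v(\alpha-\beta)^+$ when $\alpha$ is integral. This settles the case of regular $\alpha$. If $\bar\alpha=\sigma\in\{0,1\}$, use also
$\min\{v(\alpha-\beta),v(\alpha-\sigma)\}=\min\{v(\beta-\sigma),v(\alpha-\sigma)\}$.
If $v(\alpha)<0$ and $v(\beta)\ne v(\alpha)$, then $\rho_p=0$ and $\delta_p=\kappa_p$. If $v(\alpha)=v(\beta)<0$, both sides equal $v(\alpha-\beta)-2v(\alpha)$. The identity shows in particular that $\rho_p$ is symmetric.

Put $\ell_p=\fl{\log n/\log p}$, so that $\sum_p\ell_p\log p=\psi(n)\sim n$. Part (a) of the next lemma is an instance of the bound of Dwork and Robba \cite{DR}; we give a direct proof. What matters for us is that it does not depend on $k$.

\begin{lemma}\label{lem:DR}
Let $\xi\in\overline\Q_p\setminus\{0,1\}$. Choose $\varpi$ with $v(\varpi)=\nu(\xi)$, taking $\varpi=1$ if $\xi$ is regular. Write $G(\xi+\varpi T)=\sum_{j=0}^n\gamma_jT^j$.
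\begin{enumerate}
\item[(a)] $\min\{v(\gamma_0),v(\gamma_1)\}\le\min_jv(\gamma_j)+\ell_p$.
\item[(b)] Suppose that $\xi$ is regular, that $n<p^2$, and that $(z(1-z))^{-k-1}\bar G^{-2}$ is the derivative of an element of $\F_p(z)$. Then $\min\{v(G(\xi)),v(G'(\xi))\}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\overline\Q_p$. Let $V$ be the Gauss valuation on $K(T)$, which on a polynomial is the least valuation of a coefficient, and let $\cO$ be its valuation ring. For every nonzero $R\in K(T)$,
\begin{equation}\label{eq:taylor}
R(T+H)/R(T)\in1+H\cO[[H]].
\end{equation}
For polynomials this follows from $V(R^{(j)}/j!)\ge V(R)$. It extends to quotients because the right side is a group.

Put
\[
F(T)=G(\xi+\varpi T),\qquad u(T)=\Bigl(1+\frac{\varpi T}\xi\Bigr)\Bigl(1+\frac{\varpi T}{\xi-1}\Bigr),\qquad\omega=u^{-k-1}.
\]
The polynomial $u$ has integral coefficients and $u(0)=1$. Hence
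\begin{equation}\label{eq:specialize}
v(R(0))\ge V(R)\qquad\text{for all }R\in K[T,1/u].
\end{equation}
By \eqref{eq:ode}, $F$ solves $y''=(\omega'/\omega)y'+(\theta/u)y$ for some $\theta\in K$. Repeated differentiation gives $U_j,W_j\in K[T,1/u]$ such that every solution satisfies $y^{(j)}/j!=U_jy+W_jy'$. In particular,
\begin{equation}\label{eq:gammaj}
\gamma_j=U_j(0)\gamma_0+W_j(0)\gamma_1 .
\end{equation}

Now replace $T$ by $T+H$ in the differential equation, and regard $H$ as the variable. Its solutions in $K(T)[[H]]$ with initial data $(1,0)$ and $(0,1)$ are $U=\sum U_jH^j$ and $W=\sum W_jH^j$. Put $Y=F(T+H)/F(T)$ and $\Omega=\omega(T+H)/\omega(T)$. Since $Y$ is a solution, reduction of order gives
\[
W=Y\int_0^H\Omega Y^{-2}\,dH,\qquad U=Y-\frac{F'(T)}{F(T)}\,W .
\]
By \eqref{eq:taylor}, $Y$ and $\Omega Y^{-2}$ lie in $\cO[[H]]$, and $F'/F\in\cO$. Up to degree $n$, integration divides only by integers at most $n$. So $V(U_j),V(W_j)\ge-\ell_p$ for $j\le n$. Now (a) follows from \eqref{eq:specialize} and \eqref{eq:gammaj}.

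In case (b) we have $V(F)=V(\omega)=0$. Lift the assumed antiderivative to $\Q(z)$, substitute $z=\xi+T$, and multiply by the unit $(\xi(1-\xi))^{k+1}$. This gives $\omega/F^2=R_0'+pR_1$ with $R_0,R_1\in\cO$. Therefore
\[
\int_0^H\Omega Y^{-2}\,dH=\frac{F(T)^2}{\omega(T)}\Bigl(R_0(T+H)-R_0(T)+p\int_0^HR_1(T+H)\,dH\Bigr).
\]
By \eqref{eq:taylor}, the coefficients of $H^j$ on the right lie in $\cO$ for $j<p^2$. So (a) holds with $0$ in place of $\ell_p$. Since $\min_jv(\gamma_j)=0$, this proves (b).
\end{proof}

Take $\xi=\alpha\in\cZ$ in part (a). Then $\gamma_0=0$ and
$G(\alpha+\varpi T)=\gamma_1T\prod_{\beta\ne\alpha}(1+\varpi T/(\alpha-\beta))$. Taking Gauss valuations gives the first inequality below. The second follows from \eqref{eq:ends} and \eqref{eq:gauss}, because at most one $\lambda_\sigma(\alpha)$ is nonzero:
\begin{equation}\label{eq:rows}
\sum_{\beta\ne\alpha}\rho_p(\alpha,\beta)\le\ell_p,\qquad
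\sum_{\beta\ne\alpha}\kappa_p(\alpha,\beta)\log p\le\log2N .
\end{equation}
Put $D_p(\alpha)=\sum_{\beta\in\cZ\setminus\{\alpha\}}\delta_p(\alpha,\beta)$. Then
\begin{equation}\label{eq:Dp}
D_p(\alpha)\log p\le2\log2N\ \text{ always},\qquad D_p(\alpha)\le\ell_p\ \text{ if $\alpha$ is regular at $p$}.
\end{equation}

For a factor $A$, define
\[
D(A)=\frac1a\sum_p\log p\sum_{\alpha\in\cZ_A}D_p(\alpha).
\]
By \eqref{eq:gauss}, $D_p(\alpha)=v(G'(\alpha))+(n-2)\lambda_\infty(\alpha)$. So the inner sum is the valuation of the nonzero rational number $A(\infty)^{n-2}\prod_{\cZ_A}G'(\alpha)$. The product formula and Lemma \ref{lem:real}(c) give our basic lower bound:
\begin{equation}\label{eq:lower}
D(A)\ \ge\ (n-2)h-n\log2+\log g .
\end{equation}

\section{The structure at large primes}

A \emph{collision point} modulo $p$ is a multiple root of $\bar G$ in $\overline\F_p\setminus\{0,1\}$. Part (c) below extends Schur's congruence for Legendre polynomials.

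\begin{lemma}\label{lem:modp}
Let $p>\sqrt{2N}$, and put $r=\fl{n/p}$, $s=\fl{(N+k)/p}$ and $t=\fl{N/p}$.
\begin{enumerate}
\item[(a)] Every collision point has multiplicity at least $p$. So there are at most $n/p$ of them.
\item[(b)] If $r+s$ is odd, there are no collision points.
\item[(c)] If $r+s$ is even, then $r+s=2t$, the polynomial $\bar J_{t,r}$ is nonzero, and it vanishes at every collision point.
\item[(d)] If $r$ and $s$ are both odd, then $p\mid g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $p$ is odd. Write $n=rp+n_*$, $N=tp+N_*$ and $N+k=n+2k=sp+m_*$.

(a) At a collision point of multiplicity $\mu$, the lowest term of \eqref{eq:ode} gives $\mu(\mu-1)\equiv0\pmod p$.

(b) We have $2k=(s-r)p+m_*-n_*$ with $s-r$ odd. So $j_0=(p+n_*-m_*)/2$ is an integer, with $0<j_0<p$ and $p\mid k+j_0$. The two integers $n_*+1$ and $p-m_*$ lie in $[1,p]$ and have sum $2j_0+1$. Call them $j_1<j_2$. Then
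\[
0<j_1\le j_0<j_2\le p .
\]
Consider \eqref{eq:rec} modulo $p$. The factor on the right vanishes at $j_1$ and $j_2$. For $0<j<p$, the factor on the left vanishes only at $j_0$. Hence \eqref{eq:ode} has two polynomial solutions over $\F_p$: one of the form $f_1=1+\cdots$ with exponents in $[0,j_1)$, and one of the form $f_2=z^{j_0}+\cdots$ with exponents in $[j_0,j_2)$.

Since $p\nmid j_0$, we have $(f_2/f_1)'\ne0$. So $(f/\bar G)'\ne0$ for some $f\in\{f_1,f_2\}$. By \eqref{eq:ode}, the nonzero polynomial
\[
\Delta=(z(1-z))^{k+1}(f'\bar G-f\bar G')
\]
has derivative zero. It follows that
\[
\Bigl(\frac f{\Delta\bar G}\Bigr)'=(z(1-z))^{-k-1}\bar G^{-2}.
\]
Now apply Lemma \ref{lem:DR}(b) to a lift of each point of $\overline\F_p\setminus\{0,1\}$.

(c) From $N+k=2N-n$ we get $r+s-2t=\fl{(2N_*-n_*)/p}\in\{-1,0,1\}$. So if $r+s$ is even, then $r+s=2t$ and $n_*\le2N_*<n_*+p$. Take the coefficient of $X^n$ in $\Phi^N=\Phi^{N_*}(\Phi^t)^p$ modulo $p$. Since $\deg_X\Phi^{N_*}=2N_*<n_*+p$, we obtain
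\begin{equation}\label{eq:schur}
\bar J_{N,n}=\bar J_{N_*,n_*}\,\bar J_{t,r}^{\,p}.
\end{equation}
If $M<p$ and $m\le2M$, then $\bar J_{M,m}\ne0$ by \eqref{eq:J}, because the polynomials $z^j(z-1)^{m-j}$ are linearly independent. This applies to both factors in \eqref{eq:schur}. Hence $\bar G$ is a nonzero constant multiple of \eqref{eq:schur}. The first factor has degree less than $p$, so the claim follows from (a).

(d) For odd $r$ we have $J_{t,r}(1/2)=0$. By \eqref{eq:schur}, $\bar G$ and $\bar G'$ both vanish at $1/2$.
\end{proof}

\begin{lemma}\label{lem:newton}
Let $p>2n$.
\begin{enumerate}
\item[(a)] Let $\sigma\in\{0,1\}$. If $p\mid k+j$ with $1\le j\le n/2$, then exactly $j$ roots of $G$ reduce to $\sigma$, and each has $\lambda_\sigma=v_p(k+j)/j$. If there is no such $j$, then no root reduces to $\sigma$.
\item[(b)] If a root $\alpha$ is not integral at $p$, then there is a multiple $u$ of $p$ in $(N+k,2N]$, and $\lambda_\infty(\alpha)=v_p(u)/(2N+1-u)$.
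\end{enumerate}
\end{lemma}

\begin{proof}
Write $G=\sum y_jz^j$. By \eqref{eq:rec},
\[
v(y_j)-v(y_{j-1})=v(n+2k+j)-v(k+j)\qquad(1\le j\le n).
\]
There is at most one $j_-\in[1,n]$ with $p\mid k+j_-$, and at most one $j_+\in[1,n]$ with $p\mid n+2k+j_+$. If neither exists, the Newton polygon of $G$ is horizontal.

Suppose both exist. Then $p$ divides $n+j_+-2j_-$, whose absolute value is less than $2n$. So $j_+=2j_--n\le j_-$ and $n+2k+j_+=2(k+j_-)$. The rise in valuation comes no later than the fall and has the same size, so the polygon is again horizontal. Given that $j_-$ exists, this case occurs exactly when $j_->n/2$.

If only $j_-$ exists, the only nonhorizontal edge joins $(0,v(k+j_-))$ to $(j_-,0)$. If only $j_+$ exists, put $u=n+2k+j_+$. The only nonhorizontal edge then joins $(j_+-1,0)$ to $(n,v(u))$, and its length is $2N+1-u$. This proves (b), and (a) for $\sigma=0$. The case $\sigma=1$ follows from the symmetry $z\mapsto1-z$.
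\end{proof}

\section{Roots of small degree}

For $\tau\ge1$, let $I(\tau)$ be the measure of the set of $u\in(1/2,1]$ for which $\fl{\tau/u}$ is odd. Thus
\[
I(\tau)=\tau\int_\tau^{2\tau}\mathbf 1_{\fl y\text{ odd}}\ \frac{dy}{y^2}.
\]

\begin{lemma}\label{lem:I}
For all $\tau\ge1$ we have $I(\tau)-\dfrac1{4\tau+2}\ge\dfrac1{24}$.
\end{lemma}

\begin{proof}
For $\tau\le4$, integrate over the intervals shown:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
\text{range of }\tau&\text{intervals of }y&\text{lower bound for }I(\tau)&\text{upper bound for }1/(4\tau+2)\\ \hline
{[1,3/2]}&[\tau,2]&1-\tau/2\ge1/4&1/6\\
{[3/2,2]}&[\tau,2],\ [3,2\tau]&1/2-\tau/6\ge1/6&1/8\\
{[2,3]}&[3,4]&\tau/12\ge1/6&1/10\\
{[3,4]}&[\tau,4],\ [5,6]&1-13\tau/60\ge2/15&1/14
\end{array}
\]
For $\tau\ge4$, we have $1/(4\tau+2)\le1/18$, and the second mean value theorem gives
\[
I(\tau)=\frac14-\frac\tau2\int_\tau^{2\tau}(-1)^{\fl y}\frac{dy}{y^2}\ge\frac14-\frac1{2\tau}\ge\frac18.\qedhere
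\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
The second inequality follows from Lemma \ref{lem:real}(a). For the first, let $A$ be the irreducible factor with root $(1+x_0)/2$. Then $a=[\Q(x_0):\Q]$ and $A(1/2)\ne0$. Suppose that $a\log N\le\eta n$. We derive a contradiction when $\eta$ is smaller than an absolute constant. Note that $n\ge(\log2)/\eta$. In this proof $o(\cdot)$ refers to $\eta\to0$, uniformly in all other data.

\emph{Step 1: $h$ and $N/n$ are bounded.}
By Lemma \ref{lem:height}, $O(ah)$ primes divide $A(0)A(1)A(\infty)$. By \eqref{eq:Dp}, they contribute $O(ah\log N)=o(nh)$ to $D(A)$. At every other prime all roots of $A$ are regular, so those primes contribute at most $\psi(n)$. Now \eqref{eq:lower} gives $(1-o(1))h\le1+\log2+o(1)$. Hence $h\le2$ for small $\eta$. By Lemma \ref{lem:height}, $N\le4e^4n<220n$. Thus
\[
\tau=(N+k)/n\quad\text{satisfies}\quad 1\le\tau<440 .
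\]

\emph{Step 2: the primes that contribute.}
From \eqref{eq:J},
\[
J_{t,1}=t(2z-1),\qquad J_{t,2}=\tfrac t4\,Q_t,\quad\text{where }Q_t=(2t-1)(2z-1)^2-1 .
\]
Since $A$ is irreducible, the resultant $\operatorname{Res}(A,Q_t)$ vanishes for at most one $t\ge2$. Call this value $t_0$, and put $t_0=2$ if there is none.

Call $p$ \emph{exceptional} if $p\le\sqrt{2N}$, or if $p$ divides one of the nonzero integers
\[
A(0),\quad A(1),\quad A(\infty),\quad 2^aA(1/2),\quad \operatorname{Res}(A,Q_t)\ \ (2\le t\le660,\ t\ne t_0).
\]
Each of these has absolute value $e^{O(a)}$, because $h\le2$ and $\cZ_A\subset(0,1)$. So there are $O(a+\sqrt N)$ exceptional primes. By \eqref{eq:Dp}, they contribute $O((a+\sqrt N)\log N)=o(n)$ to $D(A)$.

Let $p$ be nonexceptional, with $r,s,t$ as in Lemma \ref{lem:modp}. Every $\alpha\in\cZ_A$ is regular at $p$ and has $D_p(\alpha)\le\ell_p\le1$. So $p$ contributes at most $\log p$ to $D(A)$. It contributes nothing unless some $\bar\alpha$ is a collision point. In that case Lemma \ref{lem:modp} shows that $r\ge1$, that $r+s=2t$, and that $\bar J_{t,r}(\bar\alpha)=0$ with $\bar J_{t,r}\ne0$.

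The value $r=1$ is impossible, since $p\nmid2^aA(1/2)$. If $r=2$, then $2\le t\le3N/n<660$ and $p\mid\operatorname{Res}(A,Q_t)$. This forces $t=t_0$, and so $s=2t_0-2$.

\emph{Step 3: comparison with $g$.}
By Lemma \ref{lem:modp}(d), every prime $p>\sqrt{2N}$ with $r$ and $s$ odd divides $g$. These primes include all contributing nonexceptional primes with $r$ odd. They also include all primes with $r=1$ and $s$ odd, since $n/2>\sqrt{2N}$ for small $\eta$. Therefore
\[
D(A)-\log g\ \le\sum_{p:\ r\ge4\text{ even}}\log p\ +\sum_{p:\ r=2,\ s=2t_0-2}\log p\ -\sum_{p:\ r=1,\ s\text{ odd}}\log p\ +\ o(n).
\]
We estimate the sums by the prime number theorem, using $r=\fl{n/p}$ and $s=\fl{\tau n/p}$. The first sum is
\[
n\Bigl(\frac14-\frac15+\frac16-\frac17+\cdots\Bigr)+o(n)=\Bigl(\frac56-\log2\Bigr)n+o(n).
\]
In the second sum, $n/p$ lies in a subinterval of $[2,3)$ of length at most $1/\tau$. So $p/n$ lies in an interval of length at most $\frac12-\frac1{2+1/\tau}=\frac1{4\tau+2}$, and the sum is at most $n/(4\tau+2)+o(n)$. The third sum is $I(\tau)n+o(n)$. This is uniform in $\tau<440$, since only boundedly many intervals occur. Lemma \ref{lem:I} now gives
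\[
D(A)-\log g\le\Bigl(\frac{19}{24}-\log2+o(1)\Bigr)n .
\]
On the other hand, \eqref{eq:lower} and Lemma \ref{lem:height} give
\[
D(A)-\log g\ge\Bigl(\frac12\log5-\log2-o(1)\Bigr)n .
\]
Since $\frac{19}{24}<0.8<\frac12\log5$, this is a contradiction for small $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geometry}]
By separation of variables, every spherical harmonic of degree $m$ on $S^{2q+2}$ has the form
\[
\sum_{i=0}^m(\sin\theta)^i\,P_{m+q}^{(i+q)}(\cos\theta)\,Y_i,
\]
where $Y_i$ is a spherical harmonic of degree $i$ on $S^{2q+1}$. Harmonics of different degrees are orthogonal. So if this function is nonzero and vanishes on $\Gamma$, then $P_{m+q}^{(i+q)}(\cos\theta_0)=0$ for some $i\le m$. By Theorem \ref{thm:degree}, $m$ is bounded. This proves (a).

For (b), expand the function near the origin in homogeneous harmonic polynomials. Restricting to each ray of the cone shows that every term vanishes on $\Gamma$. By (a), the function is a polynomial of bounded degree.
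\end{proof}

\section{Irreducibility}

Theorem \ref{thm:irred} follows at once from the next statement.

\begin{proposition}\label{prop:irred}
Let $c_0=\min\{1/3,\,c_1,\,c_2/12\}$, with $c_1,c_2$ as in \textup{(S)}. If $n$ is sufficiently large and $\log N\le n^{c_0}$, then $P_N^{(k)}(x)/x^\epsilon$ is irreducible over $\Q$.
\end{proposition}

\begin{proof}
Suppose not. Then $G=AB$ for factors $A,B$ of degrees $a\le n/2\le b$, with $A$ irreducible and $A(1/2)\ne0$. By Theorem \ref{thm:degree},
\begin{equation}\label{eq:alarge}
a\gg n/\log N .
\end{equation}
Put $w_\alpha=1/a$ for $\alpha\in\cZ_A$ and $w_\alpha=-1/b$ for $\alpha\in\cZ_B$. Then $\sum w_\alpha=0$ and $1/n\le|w_\alpha|\le1/a$. Sums over $\alpha\ne\beta$ below run over ordered pairs.

\emph{The energy inequality.}
Spread the mass $w_\alpha$ uniformly on the circle in $\mathbb C$ with centre $\alpha$ and radius $\frac12(2N)^{-4}$. By Lemma \ref{lem:real}(b), the corresponding open discs are disjoint. So (E) and the mean value property give
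\[
\sum_{\alpha\ne\beta}w_\alpha w_\beta\log|\alpha-\beta|\le\Bigl(\frac1a+\frac1b\Bigr)\log\bigl(2(2N)^4\bigr).
\]
The products of $\alpha-\beta$ over pairs of distinct roots in $\cZ_A^2$, in $\cZ_B^2$ and in $\cZ_A\times\cZ_B$ are rational. By the product formula, the left side therefore equals $\sum_p\log p\sum_{\alpha\ne\beta}w_\alpha w_\beta v_p(\alpha-\beta)$. Replacing $v_p(\alpha-\beta)$ by $\delta_p(\alpha,\beta)$ changes the inner sum by $-2\sum_\alpha w_\alpha^2\lambda_\infty(\alpha)\le0$. Hence
\begin{equation}\label{eq:energy}
\sum_p\log p\sum_{\alpha\ne\beta}w_\alpha w_\beta\,\delta_p(\alpha,\beta)\le O\Bigl(\frac{\log N}a\Bigr).
\end{equation}

\emph{Case 1: $N\le n^{3/2}$.}
Let $S_A$, $S_B$ and $R$ be the sums of $\delta_p(\alpha,\beta)\log p$ over all $p$ and over the pairs of distinct roots in $\cZ_A^2$, $\cZ_B^2$ and $\cZ_A\times\cZ_B$, respectively. All three are nonnegative. The left side of \eqref{eq:energy} is $S_A/a^2+S_B/b^2-2R/(ab)$, and $D(A)=(S_A+R)/a$. Thus
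\begin{equation}\label{eq:DR3}
D(A)\le3R/a+O(\log N).
\end{equation}

We now bound $R$. By \eqref{eq:Dp}, the primes $p\le\sqrt{2N}$ contribute $O(a\sqrt N\log N)$. Let $p>\sqrt{2N}$, so that $\ell_p\le1$. By \eqref{eq:ends}, $p$ cannot divide both $A(\sigma)$ and $B(\sigma)$ for any $\sigma\in\{0,1,\infty\}$. So by \eqref{eq:gauss}, a root of $A$ and a root of $B$ can have the same reduction only at a collision point.

Take a collision point where this happens, and lift it to a point $\xi$ in an unramified extension of $\Q_p$. Then $v(A(\xi))\ge1$ and $v(B(\xi))\ge1$, so $v(G(\xi))\ge2$. Since $G$ is primitive, Lemma \ref{lem:DR}(a) forces $v(G'(\xi))\le1$. As $G'=A'B+AB'$, one of $A'(\xi)$ and $B'(\xi)$ is a unit. The corresponding factor has exactly one root $\alpha_0$ with reduction $\bar\xi$. So this collision point contributes at most $D_p(\alpha_0)\log p\le\log p$ to $R$.

There are at most $n/p$ collision points modulo $p$, and none if $p>n$. Using \eqref{eq:alarge}, we get
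\[
\frac Ra\ll\sqrt N\log N+\frac na\sum_{p\le n}\frac{\log p}p\ll n^{3/4}\log n .
\]
By \eqref{eq:DR3}, $D(A)\ll n^{3/4}\log n$. But \eqref{eq:lower} and Lemma \ref{lem:height} give $D(A)\ge\frac n2\log\frac54-\log5$. This is a contradiction for large $n$.

\emph{Case 2: $N>n^{3/2}$.}
Insert $\delta_p=\kappa_p+\rho_p$ into \eqref{eq:energy}. By \eqref{eq:rows},
\[
\sum_p\log p\sum_{\alpha\ne\beta}w_\alpha w_\beta\,\rho_p(\alpha,\beta)\ge-\frac{2\psi(n)}b\ge-O(1).
\]
For $\sigma=0,1,\infty$, put
\[
\mathcal E_{p,\sigma}=\sum_{\alpha,\beta\in\cZ}w_\alpha w_\beta\min\{\lambda_\sigma(\alpha),\lambda_\sigma(\beta)\}
=\int_0^\infty\Bigl(\sum_{\lambda_\sigma(\alpha)>y}w_\alpha\Bigr)^2dy\ \ge\ 0 .
\]
These sums include the diagonal terms $\alpha=\beta$. By \eqref{eq:gauss}, \eqref{eq:ends} and \eqref{eq:alarge}, the diagonal terms have total
\[
\sum_{p,\sigma}\log p\sum_\alpha w_\alpha^2\lambda_\sigma(\alpha)\le\frac{3n\log2N}{a^2}\ll\frac{(\log N)^3}n\le1 .
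\]
The right side of \eqref{eq:energy} is also $O(1)$. We conclude that
\begin{equation}\label{eq:E0}
\sum_p\mathcal E_{p,0}\log p\ll1 .
\end{equation}

Put $E=\log N/\log n$, so that $3/2<E\le n^{c_0}$. Let $\mathcal J$ be the set of integers in $(n/4,n/2]$ with no prime factor $\le E$. Let $j\in\mathcal J$, let $p>2n$ divide $k+j$, and put $e=v_p(k+j)$. Then $1\le e\le E$, so $\gcd(e,j)=1$.

By Lemma \ref{lem:newton}(a), exactly $j$ roots reduce to $0$, each with $\lambda_0=e/j$. If $j'$ of them are roots of $A$, then $j'e/j=v_p(A(0))$ is an integer. Hence $j'=0$ or $j'=j$. So these $j$ roots all have the same weight, and
\[
\mathcal E_{p,0}\ge\Bigl(\frac jn\Bigr)^2\frac ej\ge\frac e{4n}.
\]
For a positive integer $u$, write $u^*$ for its largest divisor composed of primes greater than $2n$. Such a prime divides $k+j$ for at most one $j\in[1,n]$. So \eqref{eq:E0} gives
\begin{equation}\label{eq:Sigma}
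\Sigma:=\sum_{j\in\mathcal J}\log\,(k+j)^*\ll n .
\end{equation}

To contradict this we use a deletion argument of Erd\H os. For every nonempty arithmetic progression $\mathcal P$ of integers in $[1,n]$, and large $n$, we claim that
\begin{equation}\label{eq:erdos}
\sum_{j\in\mathcal P}\log\frac{k+j}{(k+j)^*}\le\pi(2n)\log N+|\mathcal P|\log n\le3nE+|\mathcal P|\log n .
\end{equation}
Indeed, let $\mathcal P$ have $L+1$ terms and difference $Q$. For each $p\le2n$, choose $j_p\in\mathcal P$ maximizing $v_p(k+j_p)$. The $p$-part of $k+j_p$ is at most $N$. For every other $j\in\mathcal P$ we have $v_p(k+j)\le v_p(j-j_p)$. The product of these differences $j-j_p$ divides $Q^LL!$, a number that is independent of $p$ and at most $n^L$. This proves \eqref{eq:erdos}.

For large $n$ we have $k\ge N/2$, so $\log(k+j)\ge E\log n-1$. Fix an absolute integer $E_0\ge2$ such that $c_2/(4\log y)\ge2/y$ for all $y\ge E_0$.

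If $E\ge E_0$, apply (S), and apply \eqref{eq:erdos} with $\mathcal P=\{1,\dots,n\}$. Our choice of $c_0$ gives $3/\log n\le c_2/(4\log E)$. Hence
\[
\Sigma\ge nE\log n\,\Bigl(\frac{c_2}{2\log E}-\frac3{\log n}-\frac1E\Bigr)\ge n\log n .
\]

If $E<E_0$, let $\mathcal P$ consist of the integers $j\in(n/4,n/2]$ with $j\equiv1\pmod{E_0!}$. Then $\mathcal P\subset\mathcal J$ and $|\mathcal P|\gg n$. Since $E>3/2$, \eqref{eq:erdos} gives
\[
\Sigma\ge|\mathcal P|\bigl(\tfrac12\log n-1\bigr)-3nE_0\gg n\log n .
\]
Either bound contradicts \eqref{eq:Sigma} for large $n$.
\end{proof}

\section{Common roots}

Write $n=2d+\epsilon$. By the quadratic transformation \cite[Theorem 4.1]{Sz}, $P_N^{(k)}(x)$ is a nonzero constant multiple of $x^\epsilon F_{n,k}(1-x^2)$, where
\begin{equation}\label{eq:F}
F_{n,k}(Y)=\sum_{j=0}^d\frac{(-d)_j\,(k+d+\epsilon+\frac12)_j}{j!\,(k+1)_j}\,Y^j
\end{equation}
and $(y)_j=y(y+1)\cdots(y+j-1)$. We write $n',d',\epsilon'$ for the corresponding data of $(N',k')$.

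\begin{proof}[Proof of Theorem \ref{thm:common}(b)]
It suffices to treat the case where $n$ is large and $\log N\le n^{c_0/2}$. Suppose there is a common nonzero root. By Proposition \ref{prop:irred}, every nonzero root of $P_N^{(k)}$ is a root of $P_{N'}^{(k')}$. So $n'\ge n-1$, and Lemma \ref{lem:real}(a) gives $1/(2N)\le4n'/N'$. For large $n$ it follows that
\[
\log N'\le\log(8n')+(n'+1)^{c_0/2}\le(n')^{c_0}.
\]
Thus Proposition \ref{prop:irred} also applies to $(N',k')$. Two irreducible polynomials with a common root are proportional. Since both polynomials \eqref{eq:F} have constant term $1$, we get $F_{n,k}=F_{n',k'}$. Hence $d=d'\ge2$, and comparing ratios of consecutive coefficients gives
\[
\frac{k+1+j}{d+\epsilon-\frac12}=\frac{k'+1+j}{d+\epsilon'-\frac12}\qquad(j=0,1).
\]
Subtracting the two equations gives $\epsilon=\epsilon'$, and then $k=k'$. So $(N,k)=(N',k')$, a contradiction.
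\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:common}(a)]
Suppose that $N>N'$, and that $P_N^{(k)}$ and $P_{N'}^{(k)}$ have a common root $x_0\ne0$. Then $n>n'\ge2$. We bound $n$ first, and then $k$.

\emph{Step 1: $n$ is bounded.}
Suppose $n$ is large. In this step $o(\cdot)$ refers to $n\to\infty$, uniformly in $k$ and $N'$. By the proof of part (b), $\log N>n^{c_0/2}$. Let $G$ be the polynomial attached to $(N,k)$, and let $A$ be its irreducible factor with root $(1+x_0)/2$. Lemma \ref{lem:height} gives $h\ge\frac13\log N$. So by \eqref{eq:lower},
\begin{equation}\label{eq:finallower}
D(A)\ge(1-o(1))\,nh .
\end{equation}

We claim that every $\alpha\in\cZ_A$ is integral at every prime $p>2n$. If not, apply Lemma \ref{lem:newton}(b) to both $(N,k)$ and $(N',k)$. This gives multiples $u,u'$ of $p$ in $(2k,2k+2n]$ with
\[
\frac{v_p(u)}{2N+1-u}=\lambda_\infty(\alpha)=\frac{v_p(u')}{2N'+1-u'}.
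\]
Since $p>2n$, we have $u=u'$. Then $N=N'$, a contradiction. This proves the claim.

Now we bound $D(A)$ from above, using $\delta_p=\kappa_p+\rho_p$. By \eqref{eq:rows}, the terms $\rho_p$ for all $p$, together with the terms $\kappa_p$ for $p\le2n$, contribute at most
\[
\psi(n)+\pi(2n)\log2N=o(nh).
\]
For $p>2n$, the claim shows that only $\sigma=0,1$ contribute to $\kappa_p$. For these $\sigma$ and for $1\le j\le n/2$, put
\[
\mu_{\sigma,j}=\frac1a\sum_{\substack{p>2n\\ p\mid k+j}}\log p\sum_{\alpha\in\cZ_A}\lambda_\sigma(\alpha).
\]
By Lemma \ref{lem:newton}(a), the remaining contribution to $D(A)$ is at most $\sum_{\sigma=0,1}\sum_{j\le n/2}j\mu_{\sigma,j}$.

The numbers $\mu_{\sigma,j}$ satisfy two bounds:
\[
\sum_j\mu_{\sigma,j}\le\frac1a\log|A(\sigma)|\le h,\qquad
\mu_{\sigma,j}\le\frac{\log(k+j)}j\le\frac{3h}j .
\]
The first follows from \eqref{eq:gauss} and Lemma \ref{lem:height}, and the second from Lemma \ref{lem:newton}(a). For $n\ge40$, the second gives
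\[
\sum_{0.45n<j\le n/2}\mu_{\sigma,j}\le\frac{3h\,(0.05n+1)}{0.45n}\le\frac h2 .
\]
Hence $\sum_jj\mu_{\sigma,j}\le0.45nh+0.05n\cdot h/2=0.475nh$ for each $\sigma$. Altogether,
\[
D(A)\le(0.95+o(1))\,nh .
\]
This contradicts \eqref{eq:finallower}. So $n$ is bounded by an absolute constant.

\emph{Step 2: $k$ is bounded.}
Fix $n>n'\ge2$, and regard $k$ in \eqref{eq:F} as an indeterminate. At $k=-d$, the leading coefficient of $F_{n,k}$ has a simple pole, while all other coefficients are finite and nonzero. So $(k+d)F_{n,k}$ is an Eisenstein polynomial at the prime $k+d$, and $F_{n,k}$ is irreducible over $\Q(k)$. The same argument applies to $F_{n',k}$.

These two polynomials have constant term $1$. They are distinct, because the degree determines $d$ and the linear coefficient then determines $\epsilon$. So their resultant is a nonzero, explicitly computable element of $\Q(k)$. At integers $k\ge0$, all coefficients in \eqref{eq:F} are finite and nonzero. A common root can therefore occur only at one of the finitely many zeros of this resultant.

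By Step 1 there are only finitely many pairs $(n,n')$ to consider. So $k$, and hence $N$, is bounded by an effectively computable absolute constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} J. Bourgain and Z. Rudnick, \emph{On the nodal sets of toral eigenfunctions}, Invent. Math. \textbf{185} (2011), 199--237.

\bibitem{D1} Z. Deng, \emph{A proof of the common root conjecture for Legendre polynomials}, arXiv:2609.22330 (2026).

\bibitem{D2} Z. Deng, \emph{A proof of the irreducibility conjecture for Legendre polynomials}, arXiv:2609.22336 (2026).

\bibitem{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. \textbf{259} (1980), 559--577.

\bibitem{FR} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

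\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.

\bibitem{KM} B. Kadets and D. Mangoubi, \emph{Root sharing and $2$-adic interpolation for Legendre polynomials}, arXiv:2611.09312 (2026).

\bibitem{MW} D. Mangoubi and A. Weller Weiser, \emph{Harmonic functions vanishing on a cone}, Israel J. Math. \textbf{230} (2019), 563--581; arXiv:1703.09905.

\bibitem{ND} K.-H. Nguyen-Dang, \emph{Arithmetic of Jacobi polynomials}, arXiv:2611.35364 (2026).

\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Sz} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc. Colloq. Publ. 23, 1975.

\end{thebibliography}

\end{document}
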